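\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\zfc{{\mathsf{ZFC}}}
\newcommand\zf{{\mathsf{ZF}}}
\newcommand\kp{{\mathsf{KP}}}
\newcommand\ad{{\mathsf{AD}}}
\newcommand\HOD{{\mathrm{HOD}}}
\newcommand\R{{\mathbb{R}}}
\newcommand\Gadm{G_{\mathrm{adm}}}
\newcommand\res{{\upharpoonright}}

\begin{document}
\title{$F_\sigma$ Games of Admissible Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a lower bound for the strength of Neeman's games ending at the first ordinal admissible relative to the play. If all such games with $F_\sigma$ payoff are determined, then every real belongs to an inner model with a measurable limit of Woodin cardinals.

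Thus the determinacy of these games, unlike that of projective games of any fixed countable length, cannot be proved from a proper class of Woodin cardinals.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article concerns the large cardinal strength of $F_\sigma$ games whose length is decided by the play. Aguilera \cite{Ag19} showed that $F_\sigma$ games of length $\omega^2$ are determined exactly when some admissible set containing $\R$ satisfies $\ad$ and a reflection principle. That hypothesis is weaker than infinitely many Woodin cardinals. We shall see that $F_\sigma$-determinacy becomes far stronger when admissibility is used to say when the game ends, as in the following games of Neeman \cite{Ne06}.

\begin{definition}
A sequence of reals $\vec y=\langle y_\xi:\xi<\alpha\rangle$ is \emph{admissible} if $\alpha>\omega$ and $(L_\alpha[\vec y],\in,\vec y)\models\kp$. In round $\xi$ of the game $\Gadm(C)$, Players I and II alternate $\omega$ many natural numbers to form a real $y_\xi$. The game stops as soon as the sequence $\vec y$ is admissible, and Player I wins if $\vec y\in C$.

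The set $C$ is \emph{$F_\sigma$} if, for some real $z$ and some $\Sigma_2$ sentence $\varphi$, it consists of the complete runs such that $(L_\alpha[\vec y],\in,\vec y,z)\models\varphi$.
\end{definition}

Sets which are $F_\sigma$ in this sense are $\boldsymbol\Pi^1_1$ in the codes. Neeman proved determinacy theorems for $\Gadm(C)$ from iterable models with a limit of Woodin cardinals $\kappa$ of Mitchell order $\kappa^{++}$. The converse is listed as open by Gappo and M\"uller \cite{GM26}. We prove:

\begin{theorem}\label{main}
Suppose that $\Gadm(C)$ is determined for every $F_\sigma$ set $C$. Then every real belongs to an inner model of $\zfc$ with a measurable cardinal which is a limit of Woodin cardinals.
\end{theorem}

This is not the full converse. We reach the kind of cardinal in Neeman's hypothesis, but with one normal measure rather than $\kappa^{++}$ many.

Earlier reversals of long determinacy include, for fixed countable lengths, those of Trang and Woodin \cite{Tr13}, Aguilera and M\"uller \cite{AM20}, and Aguilera and Gappo \cite{AG}. For variable countable length, the strongest we have found in the literature is that of Gappo and M\"uller \cite{GM26}. It matches their diagonal games with the sharp for a cardinal $\lambda$ below which the Woodin cardinals have order type $\lambda$. All these hypotheses are much weaker than an inaccessible limit of Woodin cardinals.

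The proof uses no fine structure. Its games combine Martin's game for the cone theorem \cite{Ma68} with Solovay's game for the measurability of $\omega_1$. Each Woodin cardinal comes from Woodin's Generation Theorem by way of the argument of Kechris and Solovay \cite{KS85}. These cardinals are stacked along a sequence of Turing degrees, as in Woodin's construction of infinitely many Woodin cardinals from $\ad$ \cite{KW10}. The main new ingredient is Lemma \ref{merge}, which produces one run obeying a growing countable family of strategies in infinitely many ways at once. This is what yields the measure.

\section{Preliminaries}
We work in $\zfc$ and identify $\R$ with $\mathbb N^{\mathbb N}$.

\subsection{Admissible sequences}
A real \emph{codes} a hereditarily countable set $b$ if it codes, in the usual way, a wellfounded extensional relation on $\mathbb N$ whose collapse is the transitive closure of $\{b\}$. An admissible set containing the code contains $b$, and decoding is $\Sigma_1$. We use the following standard facts (see \cite{Ba75}).
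\begin{enumerate}
\item[(A1)] Every $\omega_1$-sequence of reals has a countable admissible initial segment.
\item[(A2)] If $\vec x$ is admissible of length $\alpha$, then every sequence of reals of length $\alpha$ which is $\Delta_1$ over $(L_\alpha[\vec x],\in,\vec x)$ is admissible.
\item[(A3)] If $\vec x$ is admissible of length $\alpha$, then every subset of $\alpha$ of order type at most $\omega^2$ which is $\Delta_1$ over $(L_\alpha[\vec x],\in,\vec x)$ is bounded.
\end{enumerate}

\subsection{The Generation Theorem}
A \emph{prestrategy} is a continuous map $f$ from reals to strategies, for one fixed player, in games of length $\omega$. We identify it with a real coding it. It is \emph{winning in $A$ over $B$} if, for each $y\in B$, the strategy $f(y)$ is winning in the game with payoff $A$.

The \emph{strategic game} over $B$, with given parameters, has $\omega$ rounds. In round $k$, Player I plays a set $A_k\subset\R$ which is ordinal definable from the parameters and $f_0,\dots,f_{k-1}$. Player II replies with a prestrategy $f_k$ which is winning in $A_k$ over $B$. She wins if she can always reply.

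Let $T_0$ be $\zf$ without Power Set, together with countable choice for reals and the existence of $\mathcal P(\omega)$.

\begin{theorem}[Woodin; {\cite[Theorem 5.4]{KW10}}]\label{generation}
Assume $\zf$. Let $\Theta$ be a regular cardinal, $T\subset\Theta$, and $\varnothing\neq B\subset\R$. Let $P=\langle P_\zeta:\zeta<\Theta\rangle$, where $P_\zeta$ is a prewellordering of $\R$ of length at least $\zeta$. Suppose that
\[M=L_\Theta(\R)[T,P,B]\]
satisfies $T_0$ and that, in $M$, Player II wins the strategic game over $B$ with parameters $T,P,B$. Then $\HOD^M_{T,P,B}$ satisfies $\zfc$ and has a $T$-strong cardinal.
\end{theorem}

\section{Signalling games}
\begin{definition}
The \emph{signalling game} is played in rounds, like $\Gadm$. In each round one player is \emph{in charge}. That player \emph{signals} if the first number he plays in the round is $0$. Player I is in charge in the first round and at limits of signals. Otherwise, a player stays in charge until he signals, and the other player takes charge in the next round.

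The game stops when $\omega^2$ signals have been given or when the run becomes admissible.
\end{definition}

By (A3), the two ways of stopping cannot occur together. If the run becomes admissible, then one player is in charge on a final segment of it, and we say that this player \emph{stalls}. Otherwise, let $\kappa_n$ be the supremum of the rounds of the first $\omega\cdot(n+1)$ signals, and let $\kappa=\sup_n\kappa_n$. The \emph{outcome} of the run $\vec y$ is then
\[\big(\langle\deg y_\eta:\eta<\kappa\rangle,\ \langle\kappa_n:n<\omega\rangle\big),\]
where $\deg$ denotes Turing degree. In general, an \emph{outcome} is a pair $(\vec d,\vec\kappa)$, where $\vec\kappa$ is an increasing $\omega$-sequence of countable ordinals and $\vec d$ is a sequence of degrees of length $\sup\vec\kappa$.

\begin{definition}
A set $\mathcal A$ of outcomes is \emph{large} if there are a real $z$ and a strategy for one of the players, its \emph{owner}, with the following property. In every run by the strategy in which the opponent's moves in the first round compute $z$,
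\begin{enumerate}
\item the owner does not stall; and
\item if the opponent does not stall either, then the outcome is in $\mathcal A$.
\end{enumerate}
\end{definition}

Supersets of large sets are large. For each real $z$, the set of outcomes whose first degree computes $z$ is large, as witnessed by a strategy which always signals. The next lemma needs no determinacy.

\begin{lemma}\label{merge}
Suppose that a real $F(s)$ and a countable family $\mathcal F(s)$ of large sets are assigned to each countable sequence $s$ of reals. Then there are countable additively indecomposable ordinals $\kappa_0<\kappa_1<\cdots$, with supremum $\kappa$, and reals $\langle x_\xi:\xi<\kappa\rangle$ such that, for all $\xi<\kappa$:
\begin{enumerate}
\item $x_\xi$ computes $F(\vec x\res\xi)$ and a code for $\vec x\res\xi$;
\item whenever $\xi<\kappa_m$, the outcome
\[o(\xi,m)=\big(\langle\deg x_{\xi+\eta}:\eta<\kappa\rangle,\ \langle\kappa_{m+n}:n<\omega\rangle\big)\]
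belongs to every member of $\mathcal F(\vec x\res\xi)$.
\end{enumerate}
\end{lemma}
\proof
We may assume that each $\mathcal F(s)$ contains the set of all outcomes. We construct $\vec x$ in stages and declare some stages to be \emph{milestones}. The construction ends when there are $\omega^2$ milestones. The ordinal $\kappa_n$ will be the supremum of the first $\omega\cdot(n+1)$ milestones. The stages in $[\kappa_{n-1},\kappa_n)$ form the \emph{$n$th block}, where $\kappa_{-1}=0$.

Along the way we simulate runs of the signalling game. In each simulation the owner follows a fixed strategy and we play for the opponent. A simulation begun at stage $\xi$ plays its round $\eta$ at stage $\xi+\eta$. At each stage, one simulation is being \emph{watched}. At a stage $\xi$ in the $n$th block we do the following.

\begin{enumerate}
\item[(a)] For each $\mathcal A\in\mathcal F(\vec x\res\xi)$, fix a strategy and a real witnessing that $\mathcal A$ is large. For each $m\geq n$, begin a simulation with this strategy, and call $m$ its \emph{delay}. Label each new simulation by $\xi$ and a natural number.

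\item[(b)] If $\xi$ is $0$, the successor of a milestone, or a limit of milestones, choose a simulation of delay at most $n$ to be watched until the next milestone. Only countably many simulations have been begun at any stage. So by the usual bookkeeping we can arrange that every simulation of delay at most $n$ which is begun before the end of the $n$th block is chosen infinitely often in that block.

\item[(c)] Let $\mu$ be the supremum of the earlier milestones. Declare $\xi$ a milestone if $\xi>\mu+\mu$ and the opponent is in charge in the current round of the watched simulation.

\item[(d)] Choose a real $x_\xi$ as follows. Its even part codes the \emph{record} of the earlier stages, consisting of $\vec x\res\xi$, the earlier milestones, and the labelled simulated runs so far. Its odd part computes $F(\vec x\res\xi)$ and the witnessing reals from (a). It also computes, for each simulation, the restriction of the owner's strategy to the current round. These are countably many reals, all fixed before $x_\xi$ is chosen.

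\item[(e)] Play the current round of each simulation. The opponent plays one number, followed by the digits of $x_\xi$. She uses that first number to signal if, and only if, she is in charge, $\xi$ is a milestone, and $n$ is at least the delay of the simulation.
\end{enumerate}
By (d), the real produced at stage $\xi$ in any simulation is Turing equivalent to $x_\xi$.

\begin{sublemma}
No initial segment of $\vec x$, or of a simulated run, is admissible.
\end{sublemma}
\proof
Suppose first that a simulated run begun at stage $\xi$ has an admissible initial segment $\vec y$ of length $\alpha$. Its first real computes a code for $\vec x\res\xi$, so $\xi<\alpha$ and $\xi+\alpha=\alpha$. Each $x_{\xi+\eta}$ is read off uniformly from $y_\eta$. Thus $\vec x\res\alpha$ is $\Delta_1$ over $L_\alpha[\vec y]$, and it is admissible by (A2). It therefore suffices to consider $\vec x$.

Suppose that $\alpha$ is least such that $\vec x\res\alpha$ is admissible. The set of milestones below $\alpha$ can be read off from the records, so it is $\Delta_1$ over $L_\alpha[\vec x]$. The same holds for each simulated run begun before $\alpha$. By (A3), the milestones below $\alpha$ have a supremum $\mu<\alpha$, and so a single simulation is watched on a final segment of $\alpha$.

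By (A2), the run of this simulation up to stage $\alpha$ is admissible. By the previous paragraph and the minimality of $\alpha$, no shorter part of it is. Since $\mu+\mu<\alpha$ and there are no further milestones, (c) shows that the owner is in charge on a final segment of the run. So he stalls. But the opponent's first real computes the witnessing real, and this contradicts the choice of his strategy.
\endproof

By the sublemma and (A1), the construction reaches $\omega^2$ milestones at a countable stage $\kappa$. By (c), each $\kappa_n$ is additively indecomposable. Clause (1) is immediate.

For (2), suppose that $\xi<\kappa_m$ and $\mathcal A\in\mathcal F(\vec x\res\xi)$. Consider the simulation of delay $m$ begun for $\mathcal A$ at stage $\xi$. Before the $m$th block, the opponent never signals, so there is at most one signal.

Now let $n\geq m$. The simulation is chosen infinitely often in the $n$th block, and each time the opponent signals at the next milestone. She signals only at milestones, and the two players' signals alternate. Hence the signals in the $n$th block have order type $\omega$ and are cofinal in $\kappa_n$.

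Since $\xi+\kappa_n=\kappa_n$ for $n\geq m$, the simulated run ends, with nobody stalling, in the outcome $o(\xi,m)$. So $o(\xi,m)\in\mathcal A$.
\endproof

Taking $\xi=m=0$, we see that \emph{any countably many large sets have a common element}. In particular, a set and its complement cannot both be large.

For the rest of the article we assume that $\Gadm(C)$ is determined for all $F_\sigma$ sets $C$. A set of outcomes is \emph{projective} if its set of codes is.

\begin{lemma}\label{det}
Let $\mathcal A$ be a projective set of pairs $(z,o)$, where $z$ is a real and $o$ is an outcome. Then, for each $z$, either the section $\mathcal A_z$ or its complement is large. Moreover, the game of length $\omega$ with payoff $\{z:\mathcal A_z\text{ is large}\}$ is determined.
\end{lemma}
\proof
Write the assertion ``$c$ codes a member of $\mathcal A_z$'' in the form
\[\exists w_1\,\forall w_2\cdots R(z,c,w_1,\dots,w_k),\]
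where $R$ is arithmetical in a real parameter. Consider the following instance of $\Gadm$.
\begin{enumerate}
\item The first round produces a real $z$.
\item The players then play the signalling game, except that admissibility refers to the entire run, including $z$. A player who stalls loses.
\item If $\omega^2$ signals are given, Player I uses the next round to play a real $c$. In the following $k$ rounds, the players take turns playing $w_1,\dots,w_k$. Player I wins if $c$ codes the outcome and $R(z,c,w_1,\dots,w_k)$ holds.
\end{enumerate}
By (A3), the rounds in (3) take place before the run becomes admissible. Over the final admissible set, ``Player II stalls'' is $\Sigma_2$. The assertion that Player I wins by (3) is $\Sigma_1$ in the parameter of $R$. So the payoff is $F_\sigma$ and the game is determined.

Suppose that Player I has a winning strategy, and let $z$ be the result of a first round played by it. The rest of the strategy is a strategy for the signalling game. If the opponent's first real in that game computes $z$, then prefixing $z$ to the run does not affect admissibility. So in such a run Player I does not stall. If there is an outcome, then he wins (3) against all replies, so the outcome is in $\mathcal A_z$. Thus $\mathcal A_z$ is large.

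Similarly, if Player II has a winning strategy, then the complement of $\mathcal A_z$ is large for every $z$ consistent with it. Here we let Player I play a correct code in (3). In that case $\mathcal A_z$ is not large. This proves the second assertion. The first follows by applying the argument to a set $\mathcal A$ all of whose sections are equal.
\endproof

The large sets therefore form an ultrafilter on the projective sets of outcomes. It is countably complete, in the sense that a projective set containing the intersection of countably many large sets is large.

Let $\Gamma$ be the class of all sets $\{z:\mathcal A_z\text{ is large}\}$, where $\mathcal A$ is projective. It is closed under Boolean operations and continuous preimages, and all its members are determined. It contains the projective sets, so every real has a sharp, by Harrington's theorem \cite{Ha78}.

\section{Woodin cardinals}\label{secwoodin}
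Let $o=(\vec d,\vec\kappa)$ be an outcome and let $\kappa=\sup\vec\kappa$. The \emph{germ} of $o$ is the set $g$ of all subsets of $\kappa$ which differ finitely from $\{\kappa_n:n<\omega\}$. Put
\[N_o=L(\vec d,g).\]
Note that $\vec\kappa\in N_o$. Given $b_1,\dots,b_k\in N_o$, we write
\[H_{b_1,\dots,b_k}\]
for the class of sets which are hereditarily ordinal definable in $N_o$ from the parameters $\vec d,g,b_1,\dots,b_k$. This is a model of $\zfc$ with a canonical wellordering. Neither the model nor the wellordering changes if finitely many $\kappa_n$ are deleted from $o$.

By a \emph{statement} we mean an assertion about $o$ of the form
\[b\in N_o\text{ and }N_o\models\varphi(b,\vec d,\vec\kappa),\]
where $b$ is a fixed hereditarily countable set. Its truth can be read off from the sharp of any real coding both $o$ and $b$. So it is projective, uniformly in a code for $b$.

A statement holds \emph{almost surely} if the outcomes satisfying it form a large set. Each hereditarily countable set belongs to $N_o$ almost surely. Hence every statement, or else its negation, holds almost surely. Also, a statement implied by countably many almost sure statements is almost sure.

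For a real $p\in N_o$, let $\Theta_p$ be the successor of $2^{\aleph_0}$, as computed in $H_p$.

\begin{lemma}\label{stable}
Let $p$ be a real and $\rho$ an infinite countable ordinal. There is a countable set $Y$ such that $\mathcal P(\rho\times\rho)\cap H_p=Y$ almost surely. Moreover, $\Theta_p$ is almost surely equal to a fixed countable ordinal.
\end{lemma}
\proof
Identify subsets of $\rho\times\rho$ with reals, using a fixed enumeration of $\rho$. Let $Y$ be the set of all $y\subset\rho\times\rho$ which belong to $H_p$ almost surely. For $y,y'\in Y$, put $y\prec y'$ if, almost surely, $y$ precedes $y'$ in the wellordering of $H_p$. By countable completeness, $\prec$ wellorders $Y$. Both $Y$ and $\prec$ belong to $\Gamma$.

By determinacy, all sets in $\Gamma$ have the perfect set property and the property of Baire. If $Y$ were uncountable, we could pull $\prec$ back along a perfect subset and obtain a wellordering of $2^\omega$ in $\Gamma$. Its restrictions to initial segments would also be in $\Gamma$. This is impossible, by the usual argument from the Kuratowski--Ulam theorem. So $Y$ is countable, and $Y\subset H_p$ almost surely.

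Suppose that, almost surely, some subset of $\rho\times\rho$ in $H_p$ is not in $Y$. Let $y_o$ be the least one. For each pair in $\rho\times\rho$, its membership in $y_o$ has an almost sure truth value. So $y_o$ is almost surely equal to a fixed set $y$. But then $y\in Y$, a contradiction.

Taking $\rho=\omega$, we see that the reals of $H_p$ and their wellordering are almost surely constant. Now take $\rho$ to be the order type of this wellordering. Then $\Theta_p$ is the supremum of the lengths of the wellorderings in $\mathcal P(\rho\times\rho)\cap H_p$, and this is almost surely a fixed countable set.
\endproof

In $N_o$, define
\[B_p=\{y\in\R\cap H_p:p\in H_y\}.\]
This set belongs to $H_p$, and $\R\cap H_p$ is its downward closure under Turing reducibility. Moreover,
\begin{equation}\label{basis}
\text{if $q\in\R\cap H_p$ computes a member of $B_p$, then $H_q=H_p$ and $B_q=B_p$.}
\end{equation}
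In particular, $B_p$ and $\Theta_p$ depend only on the degree of $p$. The next lemma adapts the argument of \cite[Section 6]{KW10}, with Lemma \ref{det} in place of $\ad$.

\begin{lemma}\label{woodin}
Let $a$ be a countable set of pairs of countable ordinals. There is a real $p(a)$, computing a code for $a$, such that for every $p\geq_T p(a)$, almost surely
\[H_{a,B_p}\models\text{``$\Theta_p$ is a Woodin cardinal.''}\]
\end{lemma}
\proof
For $p$ computing a code for $a$, consider the following version $S(p)$ of the strategic game, defined in $N_o$. In round $k$, Player I plays a set $A_k\subset\R\cap H_p$ which is ordinal definable in $N_o$ from
\[\vec d,\ g,\ a,\ B_p,\ f_0,\dots,f_{k-1}.\]
Thus $A_k\in H_p$. Player II replies with some $f_k\in H_p$ which, in $H_p$, is a prestrategy winning in $A_k$ over $B_p$. The game depends on $p$ only through $B_p$.

This game is open for Player I. If he wins it, then his winning positions have ordinal ranks, and he has a canonical strategy: play the least legal set for which all replies lead to a smaller rank. Let $A(p;f_0,\dots,f_{k-1})$ be the move of this strategy after the replies $f_0,\dots,f_{k-1}$. If there is no such move, let it be the empty set.

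\begin{sublemma}
There is a real $p(a)$, computing a code for $a$, such that for every $p\geq_Tp(a)$, almost surely Player I does not win $S(p)$.
\end{sublemma}
\proof
In $V$, we define strategies $\sigma_k$ and prestrategies $f_k$ by recursion. Let $p_k$ be a real computing $\sigma_0,\dots,\sigma_{k-1}$ and a code for $a$. Consider the game of length $\omega$ in which Player I builds reals $u_0,u_1$ and Player II builds reals $v_0,v_1$, each playing one digit of both reals per turn. Put
\[q=u_0\oplus u_1\oplus v_0\oplus v_1\oplus p_k.\]
Player I wins if, almost surely,
\begin{equation}\label{payoff}
u_0\oplus v_0\in A(q;f_0,\dots,f_{k-1}).
\end{equation}
The payoff is in $\Gamma$, so one of the players has a winning strategy $\sigma_k$. Let $f_k(y)$ be the strategy for that player which produces his first real according to $\sigma_k$, on the pretence that the opponent's second real is $y$.

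Let $p(a)$ compute $\langle\sigma_k,p_k:k<\omega\rangle$, and let $p\geq_Tp(a)$. By Lemma \ref{stable}, $\R\cap H_p$ is almost surely a fixed countable set $Y$. Consider an outcome for which $\R\cap H_p=Y$ and for which each instance of \eqref{payoff} with $u_0,u_1,v_0,v_1\in Y$ has its almost sure truth value. There are only countably many instances, so such outcomes form a large set.

Suppose that, for this outcome, Player I wins $S(p)$. We claim that $f_k$ is a legal reply to $A(p;f_0,\dots,f_{k-1})$ for every $k$. Let $y\in B_p$, and let the opponent of $f_k(y)$ play a real in $Y$. In the corresponding run by $\sigma_k$, the real $q$ belongs to $Y$ and computes $y$. By \eqref{basis}, $B_q=B_p$, so
\[A(q;f_0,\dots,f_{k-1})=A(p;f_0,\dots,f_{k-1}).\]
Since $\sigma_k$ is winning and \eqref{payoff} has its almost sure truth value, $f_k(y)$ wins the run. This proves the claim. But then the $f_k$ form an infinite run against the canonical strategy, giving an infinite descending sequence of ranks.
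\endproof

Fix $p\geq_Tp(a)$ and an outcome for which Player I does not win $S(p)$. Write $\Theta=\Theta_p$, $B=B_p$, and $W=H_{a,B}$. Then $W\subset H_p$. We shall apply Theorem \ref{generation} in $H_p$.

For $0<\zeta<\Theta$ and $y\in B$, let $h_{\zeta,y}$ be the least surjection from $\R\cap H_p$ onto $\zeta$ in the canonical wellordering of $H_y$. If $\zeta$ has cardinality $2^{\aleph_0}$ in $H_p$, take the least bijection instead. Let $P_\zeta$ be the prewellordering induced by the map which sends $y\oplus z$ to $h_{\zeta,y}(z)$ when $y\in B$, and all other reals to $0$. Let $P_0=P_1$. The sequence $P=\langle P_\zeta:\zeta<\Theta\rangle$ is definable in $N_o$ from $\vec d$, $g$, and $B$, and it belongs to $H_p$.

Given $T\subset\Theta$ in $W$, put
\[M=L_\Theta(\R\cap H_p)[T,P,B].\]
In $H_p$, the cardinal $\Theta$ is regular and each level of $M$ has size less than $\Theta$. Also, $M$ contains a wellordering of its reals, obtained from one of the bijections $h_{\zeta,y}$. Hence $M\models T_0$.

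Consider the strategic game of $M$. Each move of Player I in it is legal in $S(p)$, and Player II has the same replies in both games. So a winning strategy for Player I in $M$ would yield one in $S(p)$. The game is open and $M$ can wellorder Player II's moves, so she wins it in $M$. By Theorem \ref{generation}, the model
\[W_T=\HOD^M_{T,P,B}\]
satisfies $\zfc$ and has a $T$-strong cardinal. It has height $\Theta$, is included in $W$, and contains all proper initial segments of $T$.

If some $\rho<\Theta$ had $\Theta$ many subsets in $W$, we could let $T$ enumerate $\Theta$ many of them, contradicting Power Set in $W_T$. Thus $\Theta$ is inaccessible in $W$. Finally, given $X\subset\Theta$ in $W$, choose $T$ to code $X$ on the even ordinals and $V_\Theta^W$ on the odd ordinals. Then $W_T=V_\Theta^W$, so this model has an $X$-strong cardinal. Hence $\Theta$ is Woodin in $W$.
\endproof

\section{The measure}
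We now combine the two constructions and prove Theorem \ref{main}.

\begin{theorem}\label{restated}
Suppose that $\Gadm(C)$ is determined for every $F_\sigma$ set $C$, and let $r\subset\omega$. There are a countable ordinal $\kappa$ and an inner model $K\models\zfc$ containing $r$ such that, in $K$, $\kappa$ is a measurable limit of Woodin cardinals.
\end{theorem}
\proof
We apply Lemma \ref{merge}. The assignments $F$ and $\mathcal F$ are defined by recursion along a sequence $\vec x$, together with countable ordinals $\delta_\xi$ and sets $Q_\xi\subset\delta_\xi$. They only matter on sequences satisfying clause (1) of that lemma, and may be defined arbitrarily elsewhere.

Given $Q_\eta$ for $\eta<\xi$, put
\[a_\xi=(\{0\}\times r)\cup\bigcup_{\eta<\xi}\big(\{1+\eta\}\times Q_\eta\big),\qquad F(\vec x\res\xi)=p(a_\xi),\]
where $p(a_\xi)$ is given by Lemma \ref{woodin}. Suppose that $x_\xi$ computes $p(a_\xi)$ and a code for $\vec x\res\xi$. Let $\delta_\xi$ be the almost sure value of $\Theta_{x_\xi}$. Since $x_\xi$ computes a code for $\xi$, we have $\xi<\delta_\xi$.

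Almost surely, $\delta_\xi$ is Woodin in $H_{a_\xi,B_{x_\xi}}$. So that model has a least subset of $\delta_\xi$ coding its $V_{\delta_\xi}$. By countable completeness, this subset is almost surely equal to a fixed set, which we call $Q_\xi$.

Let $\mathcal F(\vec x\res(\xi+1))$ consist of the sets defined by almost sure statements whose parameters are among $x_\xi$, $a_\xi$, $Q_\xi$, and the ordinals up to $\delta_\xi$. This is a countable family. For sequences of length $0$ or of limit length, let $\mathcal F$ be empty.

Let $\vec x$, $\vec\kappa$, and $\kappa$ be given by Lemma \ref{merge}. For $\xi<\kappa$, put
\[\vec d^{\,\xi}=\langle\deg x_{\xi+1+\eta}:\eta<\kappa\rangle.\]
All the outcomes $o(\xi+1,m)$ have the same germ $g$. They also have the same model
\[N=L(\vec d^{\,\xi},g).\]
This is because $x_{\xi+1}$ computes a code for $\vec x\res(\xi+1)$, so that the entire sequence of degrees can be recovered in $L(\vec d^{\,\xi},g)$.

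Let $U_\xi$, $B_\xi$, and $W_\xi$ be $H_{x_\xi}$, $B_{x_\xi}$, and $H_{a_\xi,B_{x_\xi}}$, as computed for the outcomes $o(\xi+1,m)$. These do not depend on $m$, and $W_\xi\subset U_\xi$. By the choice of $\mathcal F$, the ordinal $\delta_\xi$ is Woodin in $W_\xi$, and $Q_\xi$ is the least code in $W_\xi$ for $V_{\delta_\xi}^{W_\xi}$.

Define $a_\kappa$ as above, and put
\[\mathcal U=\{X\in\mathcal P(\kappa)\cap N:\kappa_n\in X\text{ for all but finitely many }n\}.\]
Our model is
\[K=L[a_\kappa,\mathcal U].\]
It satisfies $\zfc$ and contains $r$ and every $Q_\xi$.

\begin{sublemma}\label{stay}
For each $\xi<\kappa$, we have $K\subset W_\xi$, and $\delta_\xi$ is Woodin in $K$.
\end{sublemma}
\proof
Work in $N$. The set $Q_\xi$ is definable from $a_\xi$, $B_\xi$, $\vec d^{\,\xi}$, and $g$. For $\eta>\xi$, the set $B_\eta$ depends on $x_\eta$ only through its degree. So $Q_\eta$ is definable, uniformly in $\eta$, from $a_\eta$, $\deg x_\eta$, $\vec d^{\,\eta}$, and $g$. Both $\deg x_\eta$ and $\vec d^{\,\eta}$ are obtained from $\vec d^{\,\xi}$ and the ordinals $\xi,\eta$.

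By recursion on $\eta$, it follows that $a_\kappa$ is ordinal definable from $a_\xi$, $B_\xi$, $\vec d^{\,\xi}$, and $g$. The filter $\mathcal U$ is definable from $g$. Hence $K\subset W_\xi$.

Since $Q_\xi\in K$, the models $K$ and $W_\xi$ have the same $V_{\delta_\xi}$. Every subset of $\delta_\xi$ in $K$ belongs to $W_\xi$, and the extenders witnessing Woodinness for it lie in this common $V_{\delta_\xi}$. So $\delta_\xi$ is Woodin in $K$.
\endproof

\begin{sublemma}\label{complete}
For each $\xi<\kappa$, every function $f:\kappa\to\delta_\xi$ in $U_\xi$ is constant on a tail of $\vec\kappa$.
\end{sublemma}
\proof
Given any outcome $o=(\vec e,\vec\lambda)$, let $f_o$ be the least function from $\sup\vec\lambda$ to $\delta_\xi$ in $H_{x_\xi}$ which is not constant on a tail of $\vec\lambda$, if there is one. It depends on $\vec\lambda$ only through the germ. So if the sublemma fails, there is a counterexample $f$ which equals $f_{o(\xi+1,m)}$ for all $m$ with $\kappa_m>\xi+1$.

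For each $\nu<\delta_\xi$, consider the statement
\[\text{``$f_o$ exists and $f_o(\lambda_0)=\nu$.''}\]
Either it or its negation holds almost surely, and so defines a member of $\mathcal F(\vec x\res(\xi+1))$. By Lemma \ref{merge}(2), the statement has the same truth value for all the outcomes $o(\xi+1,m)$. For $o(\xi+1,m)$, it says that $f(\kappa_m)=\nu$. Therefore $f(\kappa_m)$ does not depend on $m$, contrary to the choice of $f$.
\endproof

If $\kappa\leq\delta_\xi$, then the identity on $\kappa$ would contradict Sublemma \ref{complete}. So $\xi<\delta_\xi<\kappa$ for all $\xi<\kappa$. By Sublemma \ref{stay}, $\kappa$ is a limit of Woodin cardinals in $K$.

The filter $\mathcal U\cap K$ belongs to $K$ and contains no bounded set. Let $f\in K$ be a function from $\kappa$ to some $\xi<\kappa$. Then $f\in W_\xi\subset U_\xi$, so by Sublemma \ref{complete} one of its fibres belongs to $\mathcal U$. Thus $\mathcal U\cap K$ is a nonprincipal $\kappa$-complete ultrafilter in $K$, and $\kappa$ is measurable in $K$.
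\endproof

\section{Concluding Remarks}
The consistency statement in the abstract is obtained as follows.

\begin{theorem}
If $\Gadm(C)$ is determined for every $F_\sigma$ set $C$, then there is a transitive set model of $\zfc$ with a measurable limit of Woodin cardinals. Consequently, this determinacy hypothesis is not provable in either of the following theories, provided the theory is consistent:
\begin{enumerate}
\item $\zfc$ + ``there is a proper class of Woodin cardinals'';
\item $\zfc$ + ``there is a measurable limit of Woodin cardinals.''
\end{enumerate}
\end{theorem}
\proof
The model $K$ of Theorem \ref{restated} is an inner model of $L[c]$, for a real $c$ coding $\vec x$ and $\vec\kappa$. Since $c^\#$ exists, $K$ has an inaccessible cardinal $\iota>\kappa$. Then $V_\iota^K$ satisfies (2) and $V_\kappa^K$ satisfies (1). The last assertion follows from G\"odel's second incompleteness theorem.
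\endproof

By contrast, theory (1) proves projective determinacy for games of every fixed countable length \cite{Ne04}. The source of the difference can be seen in Lemma \ref{merge}. In a signalling game, a player may hold the turn without announcing for how long. This lets the opponent stretch the first block of a simulated run up to any $\kappa_m$, and Sublemma \ref{complete} rests on exactly that freedom.

What remains of the converse to Neeman's theorems is the Mitchell order. Raising it would require measures at many stages below $\kappa$. These would have to be placed in such a way that the players' choices add no bounded subsets to the model, and we do not know how to arrange this.

\begin{thebibliography}{99}
\bibitem{Ag19} J. P. Aguilera, \emph{$F_\sigma$ games and reflection in $L(\R)$}, arXiv preprint, 2019.
\bibitem{AG} J. P. Aguilera and T. Gappo, \emph{Determinacy of games of fixed countable length}, announced at the Berkeley Inner Model Theory Conference, 2025.
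\bibitem{AM20} J. P. Aguilera and S. M\"uller, \emph{The consistency strength of long projective determinacy}, J. Symb. Log. 85 (2020).
\bibitem{Ba75} J. Barwise, \emph{Admissible Sets and Structures}, Springer, 1975.
\bibitem{GM26} T. Gappo and S. M\"uller, \emph{Long games just beyond fixed countable length}, arXiv:2601.03749, 2026.
\bibitem{Ha78} L. Harrington, \emph{Analytic determinacy and $0^\#$}, J. Symb. Log. 43 (1978).
\bibitem{KS85} A. S. Kechris and R. M. Solovay, \emph{On the relative consistency strength of determinacy hypotheses}, Trans. Amer. Math. Soc. 290 (1985).
\bibitem{KW10} P. Koellner and W. H. Woodin, \emph{Large cardinals from determinacy}, in Handbook of Set Theory, Springer, 2010.
\bibitem{Ma68} D. A. Martin, \emph{The axiom of determinateness and reduction principles in the analytical hierarchy}, Bull. Amer. Math. Soc. 74 (1968).
\bibitem{Ne04} I. Neeman, \emph{The Determinacy of Long Games}, de Gruyter, 2004.
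\bibitem{Ne06} I. Neeman, \emph{Determinacy for games ending at the first admissible relative to the play}, J. Symb. Log. 71 (2006).
\bibitem{Tr13} N. Trang, \emph{Generalized Solovay Measures, the HOD Analysis, and the Core Model Induction}, Ph.D. thesis, University of California, Berkeley, 2013.
\end{thebibliography}

\end{document}
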